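\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definitions}{Definitions}
\newtheorem{definition}[definitions]{Definition}
\newenvironment{proof}{\noindent{\bf Proof}\ }{\hfill$\Box$\medskip}

\newcommand{\sigmaTwo}{\Sigma_2^P}
\newcommand{\piTwo}{\Pi_2^P}
\newcommand{\bits}{\{0,1\}}

\begin{document}

\title{Freezing Strategies for Large Formulas\\
and the Hardness of Estimating Their Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\small
Lipton and Young showed that lower bounds on the complexity of a Boolean
function have short certificates, provided one accepts a polynomial loss in the
bound. For formulas over $\{\wedge,\vee,\neg\}$, we show that a
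superpolylogarithmic loss is unavoidable unless the polynomial hierarchy
collapses.

Our main tool is a game on AND/OR trees. We prove that a player who may hold a
$1/K$ fraction of the leaves fixed at each step can keep the root from changing
more than $2^{O(\log^3K)}$ times. From this we obtain the following results,
where $c>0$ is an absolute constant:
(1)~Given a formula of size $N$, it is $\sigmaTwo$-hard to approximate the size
of the smallest equivalent formula within a factor of $2^{c(\log N)^{1/3}}$.
(2)~Minimizing depth is $\sigmaTwo$-complete, and remains $\sigmaTwo$-hard with
an additive error of $c(\log N)^{1/3}$.
(3)~Unless the hierarchy collapses, neither approximation can be achieved in
randomized polynomial time with an NP oracle.
All reductions are deterministic and many-one.
\end{abstract}

\section{Introduction}

Finding the smallest formula equivalent to a given one is the problem that led
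Meyer and Stockmeyer to define the polynomial hierarchy \cite{MS72}. An upper
bound on formula size is easy to certify: exhibit the formula and let an NP
oracle check it. A lower bound seems to need an argument about all small
formulas at once.

Lipton and Young \cite{LY94} found that approximate lower bounds also have short
certificates. Their sparse version of the Min-Max Theorem yields an
{\em anti-checker}, a short list of inputs on which every small circuit makes a
mistake. They used it to place the estimation of circuit complexity, up to a
linear factor, in $\sigmaTwo\cap\piTwo$. The same argument estimates formula
size up to a polynomial factor (Proposition~\ref{upper}).

How much of this loss is necessary? Exact formula minimization is
$\sigmaTwo$-complete \cite{BU11,Jaa26}, so presumably some of it is. But those
results leave open that an NP oracle suffices to come within a factor of $1.01$.
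The familiar coNP-hardness of approximation, which comes from unsatisfiable
formulas, says nothing about algorithms that have such an oracle.

\paragraph{Hardness of approximation.}
Our main result (Theorem~\ref{main}) is a reduction from $\exists\forall$
sentences to formulas. A true sentence gives a formula of size $N$ that has an
equivalent of depth $d$, and hence of size at most $2^d$. A false sentence gives
one whose equivalents all have size greater than
\[
  2^{d}\cdot 2^{c(\log N)^{1/3}}.
\]
This gap exceeds every power of $\log N$. Thus no system of certificates
checkable with an NP oracle can determine formula size within a constant or
polylogarithmic factor, unless $\sigmaTwo=\piTwo$. We know of no earlier
$\sigmaTwo$-hardness for approximating the size of unrestricted formulas within
any factor bounded away from one.

\paragraph{A game on trees.}
The reduction needs an unusual kind of lower bound. If the bounds for its
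no-instances had short certificates, the hierarchy would collapse. So the
argument should adapt to the formula it is refuting.

We obtain such an argument from a game. One player alters the leaves of an
AND/OR tree and tries to keep the root changing. Before each move the other
player freezes a small fraction of the leaves. We show that the second player
wins quickly on every tree (Theorem~\ref{freeze}).

\paragraph{Lower bounds for parity.}
Call a set of strings {\em $\tau$-evasive} if it contains the zero string and no
$\tau$ coordinates suffice to tell zero from its other members. Given $t$ strings
from such a set, is the number of nonzero ones odd? Clearly a formula for this
needs $t\tau$ leaves. The game shows that it needs
$t\tau\cdot 2^{\Omega((\log t)^{1/3})}$ (Theorem~\ref{parity}).

\paragraph{Hiding a computation.}
It remains to turn a sentence into a set that is evasive when the sentence is
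false and far from evasive when it is true. The set must have a formula of nearly
linear size, or that formula would swallow the gap. Our set consists of the ways
to lay out a certain accepting computation on an expander graph. The layout can
avoid any small constant fraction of the graph, yet it can be checked locally.

\paragraph{What is not settled.}
We do not close the gap between $2^{c(\log N)^{1/3}}$ and the polynomial upper
bound. Our results concern formula size and circuit depth over
$\{\wedge,\vee,\neg\}$. They do not cover circuit size or formulas with parity
gates.

\section{Other Related Work}

\paragraph{Minimization.}
Hemaspaandra and Wechsung \cite{HW02} proved formula minimization hard for
parallel access to NP. Buchfuhrer and Umans \cite{BU11} proved it
$\sigmaTwo$-complete under Turing reductions, leaving its approximability open.
Jaakkola \cite{Jaa26} recently obtained a many-one reduction for the exact
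problem. For DNF formulas, Umans proved both $\sigmaTwo$-completeness
\cite{Uma01} and hardness of approximation within a polynomial factor
\cite{Uma99}. We borrow from \cite{Uma99} the idea of representing an existential
witness by a sparse set drawn from a disperser. Minimization from a truth table
is a different problem, which lies in NP; see Ilango \cite{Ila21}.

\paragraph{Upper bounds.}
Bshouty et al.\ \cite{BCGKT96} learn circuits exactly, with a polynomial loss in
size, in expected polynomial time with an NP oracle. Fortnow et al.\
\cite{FIKU08} derive such algorithms from succinct zero-sum games. Aaronson
\cite{Aar06} gives oracle evidence that their NP queries must be adaptive.

\paragraph{Formula lower bounds.}
Khrapchenko \cite{Khr71} showed that parity needs quadratic size.
Theorem~\ref{parity} is a composition theorem in the spirit of Karchmer, Raz and
Wigderson \cite{KRW95}. The theorems of H{\aa}stad \cite{Has98} and of Dinur and
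Meir \cite{DM18} have parity as the inner function, while ours has it as the
outer one. Freezing uses the observation behind Subbotovskaya's method
\cite{Sub61}, that one input of a gate can make the other irrelevant. Our player,
however, cannot choose the values of the leaves that it freezes.

\paragraph{Faulty networks.}
Section~\ref{hide} uses three known techniques: pruning a damaged expander
\cite{Upf94}, routing short disjoint paths in an expander \cite{PU89}, and
certifying reachability with distance counters \cite{KKP10}. We prove the
versions that we need.

\section{Freezing Strategies}

Logarithms are to base two.

\begin{definitions}
A {\em tree} is a rooted binary tree whose inner nodes are AND and OR gates. A
{\em state} assigns a bit to each leaf, and thereby to each node. A {\em play} is
a finite sequence of states in which each leaf changes value at most once. A
{\em move} is a step from one state to the next.

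A {\em strategy} looks at the play so far and {\em freezes} a set of leaves,
which must keep their values during the next move. Its {\em cost} is the largest
number of leaves that it ever freezes at one time.
\end{definitions}

A strategy for a subtree can be started at any point of a play. Several
strategies can be run together by freezing the union of their sets.

\begin{theorem}\label{freeze}
For every integer $r\ge3$, every tree with $W$ leaves has a strategy of cost at
most $7r2^{-r}W$ under which the root changes value fewer than $2^{6r^3}$ times.
\end{theorem}

Throughout this section, $R=2^r$.

\subsection{Reducing a tree to a few parts.}

We first dispose of long paths with small subtrees hanging from them.

\begin{lemma}\label{epochs}
Every tree with $W>R^2$ leaves contains fewer than $R^2$ disjoint subtrees,
called {\em parts}, each with at most $W/R$ leaves, for which the following
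holds. Some strategy of cost at most $2W/R$ divides every play into at most
$2R^2$ intervals, called {\em epochs}. Within an epoch the root is a fixed
function $f$ of the values of the parts. This function is a constant or an AND/OR
formula without negations that reads each part at most once. The strategy
recognizes the first state of an epoch when it occurs, and knows $f$ at that
time.
\end{lemma}

\begin{proof}
Call a node {\em large} if more than $W/R$ leaves lie below it. The root is large
and no leaf is. There are fewer than $R$ minimal large nodes, so the large nodes
can be partitioned into fewer than $R$ downward paths.

A {\em side} is a subtree whose root is not large but has a large parent. The
sides partition the leaves. Let the parts be the sides with more than $W/R^2$
leaves, and call the other sides {\em tiny}.

For each path, list from top to bottom the tiny sides whose parents lie on it.
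Cut the list into consecutive {\em groups}, closing a group as soon as it has
more than $W/R^2$ leaves. Each group has at most $2W/R^2$ leaves, and there are
fewer than $R^2+R$ groups in all.

A tiny side is {\em decisive} if it has value 1 and its parent is an OR, or value
0 and its parent is an AND. On each path, freeze the highest group that contains
a decisive side, if there is one. This costs at most $2W/R$. A frozen group still
contains a decisive side after the move, so the choice on each path can only move
upward. Begin a new epoch whenever any choice changes. There are at most
$R^2+R+1\le2R^2$ epochs.

Consider one path during one epoch. Tiny sides above the frozen group, or all its
tiny sides if no group is frozen, are never decisive. Hence their values are
constant. The sides in the frozen group are constant too. Those in lower groups
lie below the parent of a frozen decisive side, so they cannot affect the root.
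We therefore obtain $f$ by replacing every tiny side with its value at the start
of the epoch and eliminating constants.
\end{proof}

\subsection{Halving the cost.}

The next lemma concerns strategies that also give advice. Whenever the root is 1,
such a strategy {\em marks} a set of leaves for the next move. Marked leaves need
not be frozen. A move is a {\em surprise} if no marked leaf changes and yet the
root falls from 1 to 0.

\begin{lemma}\label{halve}
Suppose that, for all $W$, every tree with $W$ leaves has a strategy of cost at
most $\gamma W$ under which the root changes at most $T$ times. Then for every
$i\ge0$, every tree with $W$ leaves has a strategy that
\begin{enumerate}
\item[i.] has cost at most $(\gamma/2+3i/R)W$,
\item[ii.] marks at most $2^{-i}W$ leaves at a time, and
\item[iii.] allows at most $E_i=R^{5i}(2T+1)$ surprises.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $i$. For $i=0$, freeze nothing and mark every leaf.

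Assume the claim for $i$. If $W\le R^2$, freeze and mark nothing. Each leaf
changes at most once, so there are at most $R^2\le E_{i+1}$ surprises.

Otherwise run the strategy of Lemma~\ref{epochs}. At the start of each epoch,
discard all strategies running on the parts and proceed as follows. If $f$ is
constant, nothing more is needed in this epoch.

If $f$ is not constant, a {\em term} of $f$ is a set of parts reached by
descending from its root, following both children at each AND and one child at
each OR. Then $f=1$ exactly when all parts of some term are 1. The {\em weight}
of a term is the total number of leaves in its parts.

\medskip\noindent
{\em Case 1: every term has weight at most $W/2$.}
Run the inductive strategy on every part. The total cost is at most
$2W/R+(\gamma/2+3i/R)W$. When the root is 1, choose a term whose parts are all 1,
and mark the leaves marked by their strategies. These number at most
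$2^{-i}W/2$. A surprise within the epoch is a surprise for one of those parts.
So there are at most $R^2E_i$ of them.

\medskip\noindent
{\em Case 2: some term $P$ has weight greater than $W/2$.}
Mark nothing. On each part outside $P$, run the strategy from the hypothesis of
the lemma. This costs at most $\gamma W/2$. At most $R^2T$ moves change the value
of one of these parts, and those moves cut the epoch into at most $R^2T+1$
intervals.

Within one interval, $f$ is the conjunction of a fixed, possibly empty, subset of
$P$. To see this, follow the descent that defines $P$. At each OR, the child not
followed is constant during the interval. If it is 0, the OR equals the child
that was followed. If it is 1, the OR is the empty conjunction.

Whenever this conjunction is 0, freeze all leaves of one of its members that has
value 0. This costs at most $W/R$ and keeps the root at 0 for the rest of the
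interval. Thus the root falls at most once within each interval. Counting the
moves between intervals, it falls at most $2R^2T+1\le R^2E_i$ times in the epoch.
The total cost is at most $(\gamma/2+3/R)W$.

\medskip
In both cases (i) and (ii) hold for $i+1$. Allow one more surprise for the move
that ends each epoch. The total is at most
$2R^2(R^2E_i+1)\le R^5E_i=E_{i+1}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{freeze}}\
Apply Lemma~\ref{halve} with $i=r$, and freeze the marked leaves as well. Now
every fall of the root is a surprise, and the root rises at most once more often
than it falls. So if the hypothesis of the lemma holds for $(\gamma,T)$, it also
holds for $(\gamma',T')$, where
\[
  \gamma'=\frac{\gamma}{2}+\frac{3r+1}{R},
  \qquad
  T'=2R^{5r}(2T+1)+1 .
\]
In particular, $2T'+1\le R^{6r}(2T+1)$. Freezing everything shows that the
hypothesis holds for $(1,0)$. After $r$ repetitions,
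\[
  \gamma\le 2^{-r}+\frac{2(3r+1)}{R}\le 7r2^{-r}
  \qquad\mbox{and}\qquad
  2T+1\le R^{6r^2}=2^{6r^3}.
\]
\hfill$\Box$

\section{Evasiveness vs.~Formula Size}

\begin{definitions}
A {\em formula} is a tree whose leaves are labeled with variables or negated
variables. Its {\em size} is its number of leaves. We write $L(\Phi)$ and
$D(\Phi)$ for the least size and the least depth of a formula equivalent to
$\Phi$.
\end{definitions}

Negations at inner nodes can be pushed to the leaves, so allowing them changes
neither measure. Unfolding shows that $D(\Phi)$ is also the least depth of a
circuit with binary AND and OR gates and free negations. Always
$L(\Phi)\le2^{D(\Phi)}$.

\begin{definition}
A set $S\subseteq\bits^k$ is {\em $\tau$-evasive} if $0^k\in S$ and, for every
set $A$ of at most $\tau$ coordinates, some nonzero $z\in S$ is zero on $A$.
\end{definition}

\begin{theorem}\label{parity}
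Let $S$ be $\tau$-evasive, let $r\ge3$ be an integer, and let
$t\ge2^{6r^3+1}$. Suppose that on every input $(z^1,\dots,z^t)\in S^t$ a formula
outputs the parity of the number of nonzero blocks $z^i$. Then its size is
greater than $t\tau\,2^r/(14r)$.
\end{theorem}

\begin{proof}
Suppose not. Theorem~\ref{freeze} gives a strategy of cost at most $t\tau/2$ for
the underlying tree. Each input to the formula defines a state. We play against
the strategy, starting from the input in which all blocks are zero.

As long as at least $t/2$ blocks are zero, one of them is read by at most $\tau$
of the frozen leaves. Replace that block with a nonzero member of $S$ that
vanishes on the coordinates read by those leaves. No frozen leaf changes. Each
block is replaced at most once, so each leaf changes at most once.

The input stays in $S^t$, so every move changes the root. We can make at least
$t/2\ge2^{6r^3}$ moves, contradicting Theorem~\ref{freeze}.
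\end{proof}

\section{Evasive Sets from Quantified Sentences}\label{hide}

We reduce from the $\sigmaTwo$-complete problem of deciding sentences
$(\exists u)(\forall w)\,\varphi(u,w)$. By padding, we may assume that $\varphi$
is described by exactly $n$ bits, that $u,w\in\bits^n$, and that $n$ is a
sufficiently large power of two. A {\em witness} is a $u$ such that
$\varphi(u,w)=1$ for all $w$.

\begin{theorem}\label{gadget}
Given such a sentence, one can compute in polynomial time a power of two $m$,
with $n\le m\le n^{O(1)}$, and a formula $\Gamma$ of depth
$\log m+O(\log\log m)$. Exactly $m$ of its variables are designated
{\em switches}. The set $S$ of satisfying assignments of $\Gamma$ has these
properties.
\begin{enumerate}
\item The zero assignment is in $S$, and every other member of $S$ sets some
switch to 1.
\item If the sentence is true, there is a set of $m/n$ switches such that every
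nonzero member of $S$ sets one of them to 1.
\item If the sentence is false, $S$ is $(m/400)$-evasive.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. The variables are grouped into $m$
cells, and the cells into classes. Each $u$ selects a $1/n$ fraction of the
classes. A nonzero solution has to prove that every $u$ whose classes it leaves
untouched fails to be a witness.

\subsection{A verifier that tolerates erasures.}

Let $F$ be the field with $Q=16n^2$ elements. Fix a surjective
$\mathbb{F}_2$-linear map $\pi:F\to\bits^{\log n}$, and let $\pi_1$ be its first
coordinate. For $u\in\bits^n$, let $p_u$ be the polynomial of degree less than
$n$ whose coefficients are the bits of $u$.

A {\em class} is a triple $(a,y,b)\in F\times F\times\bits^{\log n}$. There are
$M=Q^2n$ classes, and we identify them with $1,\dots,M$. Define
\[
  J_u=\{(a,y,\pi(y\,p_u(a))) : a,y\in F\},
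  \qquad
  e_\varphi(a,y,b)=\pi_1(y\,p_\varphi(a)).
\]
Note that $|J_u|=M/n$. The bits $e_\varphi$ form an error-correcting encoding of
$\varphi$. We need this encoding because no small set of cells can be trusted to
hold any piece of the sentence.

We use the list-decoding theorem of Guruswami and Sudan \cite{GS99}. Given $P$
distinct points of $F^2$, one can list all polynomials of degree less than $n$
that pass through more than $\sqrt{nP}$ of them, in time polynomial in $P$, $n$
and $|F|$.

\begin{lemma}\label{verifier}
There is a nondeterministic polynomial-time machine $V$, independent of the
sentence, with the following property. Suppose $x\in\{0,1,*\}^M$ agrees with
$e_\varphi$ outside the set $X=\{v:x_v=*\}$. Then $V$ accepts $x$ if and only if
$|X|\le M/4$ and no witness $u$ has $J_u\subseteq X$.
\end{lemma}

\begin{proof}
The machine reads $n$ from the length of $x$ and rejects if $|X|>M/4$. The map
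$\varphi\mapsto e_\varphi$ is linear over $\mathbb{F}_2$. Two distinct encodings
differ on at least a fraction $(1-n/Q)/2>1/4$ of the classes. So $V$ recovers
$\varphi$ by solving a linear system.

Next it lists all $u$ with $J_u\subseteq X$. Call $a\in F$ {\em light} if $X$
contains at most half of the classes with first coordinate $a$. At least $Q/2$
elements are light. For each light $a$, compute by exhaustive search
\[
  C_a=\{\zeta\in F : (a,y,\pi(y\zeta))\in X \mbox{ for all } y\in F\}.
\]

We claim that $|C_a|\le n$. Suppose $C_a$ is nonempty, and choose $y\in F$ and
$\zeta,\zeta'\in C_a$ uniformly and independently. Let $k_y$ be the number of $b$
with $(a,y,b)\in X$. Then
\[
  \frac2n\le\frac1{{\rm E}[k_y]}\le{\rm E}\Big[\frac1{k_y}\Big]
  \le\Pr[\pi(y\zeta)=\pi(y\zeta')]\le\frac1{|C_a|}+\frac1n .
\]
The third inequality holds because, given $y$, the value $\pi(y\zeta)$ lies in a
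set of size $k_y$. The last holds because $y(\zeta-\zeta')$ is uniform when
$\zeta\ne\zeta'$. This proves the claim.

So there are at most $Qn$ points $(a,\zeta)$ with $a$ light and $\zeta\in C_a$.
If $J_u\subseteq X$, then $p_u$ passes through at least $Q/2$ of them. Since
$\sqrt{n\cdot Qn}=Q/4$, list decoding finds every such $u$. The machine discards
any other candidates. For each remaining $u$ it guesses a $w$ and checks that
$\varphi(u,w)=0$.
\end{proof}

Take $V$ to be a one-tape machine. Let $H=n^{O(1)}$ be a power of two that is at
least twice both $M$ and the running time of $V$. We use the standard tiling form
of the Cook--Levin theorem \cite{vEB97}. There is a finite set of {\em tiles},
depending only on $V$, with horizontal and vertical compatibility relations.
Whether a tile is {\em allowed} at position $(i,j)$ depends only on the tile and
on which of $i=1$, $i=H$, $i\le M$, $j=1$ and $j=H$ hold. A tile allowed at
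$(i,1)$ with $i\le M$ {\em displays} a symbol of $\{0,1,*\}$.

A {\em tiling} fills the $H\times H$ square with allowed tiles so that neighbors
are compatible. The machine accepts $x$ if and only if some tiling displays $x$
in positions $(1,1),\dots,(M,1)$.

\subsection{A network that tolerates faults.}

Let $m=H^6$. Since $m$ is a square, one can construct in polynomial time an
8-regular multigraph $G$ on $m$ vertices whose second eigenvalue is at most
$5\sqrt2$ \cite{GG81}; see \cite[Section 8]{HLW06}. Hence at least
$(8-5\sqrt2)|B|(m-|B|)/m$ edges leave any vertex set $B$. When $|B|\le5m/8$,
this is at least $|B|/3$. We call the vertices {\em cells}.

\begin{lemma}\label{network}
For every set $A$ of at most $m/400$ cells there is a connected set $C$ of more
than $7m/8$ cells, disjoint from $A$, with these properties.
\begin{enumerate}
\item[i.] $C$ contains $H^2$ disjoint connected sets, each of size at least
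$H^3$.
\item[ii.] Any list of at most $3H^2$ pairs of subsets of $C$, each subset of
size at least $H^3$, can be joined by vertex-disjoint paths in $C$, one path for
each pair.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $C$ equal to the complement of $A$. While some nonempty
$Y\subseteq C$ with $|Y|\le m/2$ has fewer than $|Y|/6$ edges to $C\setminus Y$,
delete $Y$ from $C$.

Let $B$ be the union of the sets deleted so far. At most $8|A|+|B|/6$ edges leave
$B$. If $|B|\le5m/8$, it follows that $|B|\le48|A|<m/8$. One deletion adds at
most $m/2$ cells, so by induction this bound always holds. At the end,
$|C|\ge m-49|A|>7m/8$. Every $Y\subseteq C$ with $|Y|\le m/2$ then has at least
$|Y|/48$ neighbors in $C\setminus Y$. In particular, $C$ is connected.

For (i), root a spanning tree of $C$ and repeatedly cut off a minimal subtree
with at least $H^3$ cells. Each such subtree has at most $8H^3$ cells. We obtain
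at least $(7m/8-H^3)/(8H^3)\ge H^2$ of them.

For (ii), choose the paths one at a time, each with at most $150\log m$ cells.
The set $U$ of cells already used then has size at most
$450H^2\log m\le H^3/100$. Take either set of the next pair, remove $U$, and grow
a ball around what remains inside $C\setminus U$. The ball $Y$ always has size at
least $99|U|$. While $|Y|\le m/2$, one step adds at least
$|Y|/48-|U|\ge|Y|/100$ cells. So after at most $71\log m$ steps, both balls have
more than $m/2$ cells and must meet.
\end{proof}

\subsection{Laying out a computation on the network.}

Assign $m/M$ cells to each class, in any fixed way. A tile may be placed in any
cell, so tiles must carry pointers to their neighbors.

A {\em label} consists of a position $(i,j)$ in the square, a tile, and the names
of two cells, called its {\em right} and {\em up} pointers. There are two kinds
of {\em goal}:
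\begin{itemize}
\item a pair $(\alpha,\lambda)$ of a cell and a label, which is {\em met} by the
cell $\alpha$ if that cell has label $\lambda$;
\item a pair $(v,b)$ of a class and a bit, which is met by every cell of class
$v$ if $b=e_\varphi(v)$.
\end{itemize}

Each cell has $O(\log m)$ Boolean variables. They encode a switch, an optional
label, and six slots. A slot is empty or {\em holds} a goal together with a
counter in $\{0,\dots,m-1\}$. Absent labels and empty slots are encoded by zeros.
The formula $\Gamma$ says that every cell is well formed and obeys these rules.
\begin{enumerate}
\item[R1.] Either all its variables are 0, or its switch is 1 and it holds a goal
$(\alpha,\lambda)$ in which $\lambda$ has position $(1,1)$.
\item[R2.] For each goal it holds, either it meets the goal or a neighbor in $G$
holds the same goal with a smaller counter.
\item[R3.] If it has a label, with position $(i,j)$ and pointers $\alpha$ (right)
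and $\beta$ (up), then the tile is allowed at $(i,j)$ and the following hold.
\begin{enumerate}
\item If $i<H$, it holds a goal $(\alpha,\lambda')$, where $\lambda'$ has
position $(i+1,j)$ and a horizontally compatible tile.
\item If $j<H$, it holds a goal $(\beta,\lambda'')$, where $\lambda''$ has
position $(i,j+1)$ and a vertically compatible tile.
\item If $i,j<H$, the up pointer of $\lambda'$ equals the right pointer of
$\lambda''$.
\item If $j=1$, $i\le M$, and the tile displays a bit $b$, it holds the goal
$(i,b)$.
\end{enumerate}
\end{enumerate}

For a given cell, its name, its class $v$ and the bit $e_\varphi(v)$ are
constants. Its rules are then a Boolean combination of constantly many tests.
Each test is a condition on tiles, or an equality, order or successor test on
numbers of $O(\log m)$ bits. So the rules of one cell have a formula of depth
$O(\log\log m)$. A balanced conjunction over the cells gives $\Gamma$ the stated
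depth, and it can be built in polynomial time.

\medskip
\noindent{\bf Proof of Theorem \ref{gadget}}\
The zero assignment obeys all the rules, so property 1 follows from R1.

\medskip\noindent
{\em Property 2.} Let $u$ be a witness and let $z\in S$ be nonzero. By R2 and
descent on the counters, every goal held anywhere is met by some cell that holds
it. By R1, that cell has its switch set. Also by R1, some cell $\alpha_{1,1}$ has
a label with position $(1,1)$.

Define $\alpha_{i+1,1}$ to be the right pointer of $\alpha_{i,1}$, and
$\alpha_{i,j+1}$ to be the up pointer of $\alpha_{i,j}$. By R3(a) and R3(b), the
cell $\alpha_{i,j}$ has a label with position $(i,j)$. By R3(c) and induction on
$j$, the right pointer of $\alpha_{i,j}$ is $\alpha_{i+1,j}$ for all $i<H$. So
the tiles of these cells form a tiling, and $V$ accepts the string $x$ that it
displays.

By R3(d), whenever $x_v\ne*$ we have $x_v=e_\varphi(v)$, and some cell of class
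$v$ has its switch set. By Lemma~\ref{verifier}, $x_v\ne*$ for some $v\in J_u$.
Thus $z$ sets one of the $m/n$ switches belonging to the classes in $J_u$.

\medskip\noindent
{\em Property 3.} Suppose there is no witness, and let at most $m/400$ variables
be given. Apply Lemma~\ref{network} to the set $A$ of cells containing them. We
construct a nonzero member of $S$ that is zero outside $C$.

Let $x_v=e_\varphi(v)$ if at least half the cells of class $v$ lie in $C$, and
let $x_v=*$ otherwise. There are at most $M/4$ stars. So $V$ accepts $x$, and we
fix a tiling that displays it.

Give each position $p$ of the square its own set $C_p$ from
Lemma~\ref{network}(i), and choose a cell $\alpha_p\in C_p$. Give $\alpha_p$ the
label $\lambda_p$ consisting of $p$, the tile at $p$, and pointers to the cells
chosen for the positions to its right and above it. Pointers that would leave the
square are arbitrary. No other cell has a label.

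Rule R3 requires at most three goals of each $\alpha_p$. The {\em target} of a
required goal $(\alpha_{p'},\lambda_{p'})$ is $C_{p'}$. The target of a required
goal $(v,x_v)$ is the set of cells of class $v$ in $C$, which has size at least
$m/(2M)\ge H^3$. By Lemma~\ref{network}(ii), we can join each $C_p$ to each of
its targets, with all the paths disjoint. Now distribute the goals:
\begin{itemize}
\item every cell of $C_p$ holds $(\alpha_p,\lambda_p)$ and the goals required of
$\alpha_p$;
\item every cell of a path holds the goal for which the path was chosen;
\item every cell of $C$ holds $(\alpha_{(1,1)},\lambda_{(1,1)})$ and has its
switch set.
\end{itemize}

No cell holds more than $4+1+1=6$ goals. The holders of any one goal form a
connected set containing a cell that meets it. Let each counter be the distance
to such a cell within that set. Then R1, R2 and R3 all hold.
\hfill$\Box$

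\section{Estimating Formula Size and Depth}

\subsection{The reduction.}

\begin{theorem}\label{main}
There are a constant $c>0$ and a deterministic polynomial-time algorithm that
maps a sentence $(\exists u)(\forall w)\,\varphi(u,w)$ to a formula $\Phi$, of
size $N$, and an integer $d$, such that
\begin{enumerate}
\item if the sentence is true, then $D(\Phi)\le d$, and hence $L(\Phi)\le2^d$;
\item if it is false, then $L(\Phi)>2^{\,d+c(\log N)^{1/3}}$, and hence
$D(\Phi)>d+c(\log N)^{1/3}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $m$, $\Gamma$ and $S$ from Theorem~\ref{gadget}. Let $r$ be the largest
integer for which $t=2^{6r^3+1}$ is at most $n$. Then
$r=\Theta((\log n)^{1/3})$, and $r\ge3$ because $n$ is large. Let $g(z)$ be the
OR of the switches of $z$. On $t$ disjoint blocks of variables, define
\[
  \Phi(z^1,\dots,z^t)=
  \Big(\bigwedge_{i=1}^t\Gamma(z^i)\Big)\wedge
  \big(g(z^1)\oplus\cdots\oplus g(z^t)\big).
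\]
We write the parity as the usual formula of depth $2\log t$, obtained by
recursively expanding $a\oplus b$ as $(a\wedge\neg b)\vee(\neg a\wedge b)$. Then
$N=n^{O(1)}$. Let $d_\Gamma$ be the larger of $\log m$ and the depth of $\Gamma$,
and put
\[
  d=1+\log t+d_\Gamma=\log(tm)+O(\log\log m).
\]

Suppose the sentence is true. Let $g'$ be the OR of the $m/n$ switches from
property 2. On $S$, both $g$ and $g'$ say whether $z$ is nonzero. Outside $S^t$,
the first conjunct of $\Phi$ is 0. So replacing $g$ with $g'$ gives an equivalent
formula. Its second conjunct has depth at most
$2\log t+\log(m/n)\le\log t+\log m$. Hence $D(\Phi)\le d$.

Suppose the sentence is false. Then $S$ is $(m/400)$-evasive. On $S^t$, any
formula equivalent to $\Phi$ computes the parity of the number of nonzero blocks.
By Theorem~\ref{parity},
\[
  L(\Phi)>\frac{tm\,2^r}{5600\,r}
  \ge 2^{\,d+r-\log r-O(\log\log m)}\ge2^{\,d+r/2}.
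\]
The last step holds for large $n$, since $\log\log m=O(\log r)$. Finally,
$\log N=O(\log n)$ gives $r/2\ge c(\log N)^{1/3}$ for an absolute constant $c>0$.
\end{proof}

\begin{corollary}
Given a formula and an integer $d$, deciding whether an equivalent circuit of
depth at most $d$ exists is $\sigmaTwo$-complete under many-one reductions.
\end{corollary}

\begin{proof}
Hardness is immediate from Theorem~\ref{main}. For membership, every formula of
size $N$ has an equivalent of depth $O(\log N)$ \cite{Spi71}. So either the
answer is yes, or $2^d$ is polynomial in $N$. In the second case, guess a formula
of depth at most $d$ and check equivalence with an NP oracle.
\end{proof}

\subsection{The limits of anti-checkers.}

For comparison, here is the argument of Lipton and Young as it applies to
formulas. It rests on their Theorem 2 \cite{LY94}. In a zero-sum game with
payoffs in $[0,1]$, a player whose opponent has $k$ pure strategies can come
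within $\epsilon$ of the value by playing uniformly from a multiset of
$O(\epsilon^{-2}\log k)$ pure strategies.

\begin{proposition}\label{upper}
There are a constant $b$ and a $\sigmaTwo$ procedure that, given a formula $\Phi$
on $n\ge2$ variables and a positive integer $s$, accepts if $L(\Phi)>n^bs$ and
rejects if $L(\Phi)\le s$.
\end{proposition}

\begin{proof}
Reject if $s$ is at least the size of $\Phi$. Otherwise consider the game in
which one player picks a formula of size at most $s$ and the other picks an
input. The first pays 1 if the formula disagrees with $\Phi$ on that input. Take
$\epsilon=1/8$.

If the value is at most $1/4$, then $\Phi$ is the majority of $O(n)$ formulas of
size at most $s$. Majority has formulas of polynomial size \cite{Val84}, so
$L(\Phi)\le n^bs$ for a suitable $b$.

If the value exceeds $1/4$, there is a list of $O(s\log n)$ inputs on which every
formula of size at most $s$ makes a mistake. No such list exists when
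$L(\Phi)\le s$. The procedure guesses the list and checks it with one NP query.
\end{proof}

Theorem~\ref{main} limits how far this can be improved, whether by anti-checkers
or by any other kind of certificate.

\begin{corollary}
Let $c$ be the constant of Theorem~\ref{main}, and let $N$ denote the size of the
given formula $\Phi$.
\begin{enumerate}
\item If Proposition~\ref{upper} holds with $2^{c(\log N)^{1/3}}$ in place of
$n^b$, then $\sigmaTwo=\piTwo$.
\item Suppose a randomized polynomial-time algorithm with an NP oracle, with
probability at least $2/3$, outputs an upper bound on $L(\Phi)$ that is within a
factor $2^{c(\log N)^{1/3}}$, or an upper bound on $D(\Phi)$ that is within an
additive $c(\log N)^{1/3}$. Then the polynomial hierarchy collapses.
\end{enumerate}
\end{corollary}

\begin{proof}
In the first case, run the procedure on the output of Theorem~\ref{main} with
$s=2^d$. It accepts exactly the false sentences, so $\piTwo\subseteq\sigmaTwo$.

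In the second case, the algorithm decides the sentence, so
$\sigmaTwo\subseteq{\rm BPP}^{\rm NP}$. The theorem that
${\rm NP}\subseteq{\rm BPP}$ implies ${\rm PH}={\rm BPP}$ relativizes
\cite{Zac88}. Applied relative to SAT, it gives
${\rm PH}={\rm BPP}^{\rm NP}\subseteq\Sigma_3^P$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aar06}
Scott Aaronson.
\newblock Oracles are subtle but not malicious.
\newblock In {\em Proc. of the 21st IEEE Conf. on Computational Complexity}, 2006.

\bibitem{BCGKT96}
Nader~H. Bshouty, Richard Cleve, Ricard Gavald\`a, Sampath Kannan, and Christino Tamon.
\newblock Oracles and queries that are sufficient for exact learning.
\newblock {\em Journal of Computer and System Sciences}, 52(3), 1996.

\bibitem{BU11}
David Buchfuhrer and Christopher Umans.
\newblock The complexity of Boolean formula minimization.
\newblock {\em Journal of Computer and System Sciences}, 77(1):142--153, 2011.

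\bibitem{DM18}
Irit Dinur and Or Meir.
\newblock Toward the KRW composition conjecture: Cubic formula lower bounds via
communication complexity.
\newblock {\em Computational Complexity}, 27(3), 2018.

\bibitem{FIKU08}
Lance Fortnow, Russell Impagliazzo, Valentine Kabanets, and Christopher Umans.
\newblock On the complexity of succinct zero-sum games.
\newblock {\em Computational Complexity}, 17(3), 2008.

\bibitem{GG81}
Ofer Gabber and Zvi Galil.
\newblock Explicit constructions of linear-sized superconcentrators.
\newblock {\em Journal of Computer and System Sciences}, 22(3), 1981.

\bibitem{GS99}
Venkatesan Guruswami and Madhu Sudan.
\newblock Improved decoding of Reed--Solomon and algebraic-geometry codes.
\newblock {\em IEEE Transactions on Information Theory}, 45(6), 1999.

\bibitem{Has98}
Johan H{\aa}stad.
\newblock The shrinkage exponent of De Morgan formulas is 2.
\newblock {\em SIAM Journal on Computing}, 27(1), 1998.

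\bibitem{HW02}
Edith Hemaspaandra and Gerd Wechsung.
\newblock The minimization problem for Boolean formulas.
\newblock {\em SIAM Journal on Computing}, 31(6), 2002.

\bibitem{HLW06}
Shlomo Hoory, Nathan Linial, and Avi Wigderson.
\newblock Expander graphs and their applications.
\newblock {\em Bulletin of the AMS}, 43(4), 2006.

\bibitem{Ila21}
Rahul Ilango.
\newblock The minimum formula size problem is (ETH) hard.
\newblock In {\em Proc. of the 62nd IEEE Symp. on Foundations of Computer Science}, 2021.

\bibitem{Jaa26}
Reijo Jaakkola.
\newblock Propositional formula minimization is $\Sigma_2^p$-complete under
many-one reductions.
\newblock arXiv:2610.34516, 2026.

\bibitem{KRW95}
Mauricio Karchmer, Ran Raz, and Avi Wigderson.
\newblock Super-logarithmic depth lower bounds via the direct sum in
communication complexity.
\newblock {\em Computational Complexity}, 5, 1995.

\bibitem{Khr71}
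V.~M. Khrapchenko.
\newblock Complexity of the realization of a linear function in the class of
$\Pi$-circuits.
\newblock {\em Mathematical Notes}, 9, 1971.

\bibitem{KKP10}
Amos Korman, Shay Kutten, and David Peleg.
\newblock Proof labeling schemes.
\newblock {\em Distributed Computing}, 22(4), 2010.

\bibitem{LY94}
Richard~J. Lipton and Neal~E. Young.
\newblock Simple strategies for large zero-sum games with applications to
complexity theory.
\newblock In {\em Proc. of the 26th ACM Symp. on Theory of Computing}, 1994.

\bibitem{MS72}
Albert~R. Meyer and Larry~J. Stockmeyer.
\newblock The equivalence problem for regular expressions with squaring requires
exponential space.
\newblock In {\em Proc. of the 13th IEEE Symp. on Switching and Automata Theory}, 1972.

\bibitem{PU89}
David Peleg and Eli Upfal.
\newblock Constructing disjoint paths on expander graphs.
\newblock {\em Combinatorica}, 9(3), 1989.

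\bibitem{Spi71}
Philip~M. Spira.
\newblock On time-hardware complexity tradeoffs for Boolean functions.
\newblock In {\em Proc. of the 4th Hawaii Symp. on System Sciences}, 1971.

\bibitem{Sub61}
B.~A. Subbotovskaya.
\newblock Realizations of linear functions by formulas using $\vee$, $\&$, $\neg$.
\newblock {\em Soviet Mathematics Doklady}, 2, 1961.

\bibitem{Uma99}
Christopher Umans.
\newblock Hardness of approximating $\Sigma_2^p$ minimization problems.
\newblock In {\em Proc. of the 40th IEEE Symp. on Foundations of Computer Science}, 1999.

\bibitem{Uma01}
Christopher Umans.
\newblock The minimum equivalent DNF problem and shortest implicants.
\newblock {\em Journal of Computer and System Sciences}, 63(4), 2001.

\bibitem{Upf94}
Eli Upfal.
\newblock Tolerating a linear number of faults in networks of bounded degree.
\newblock {\em Information and Computation}, 115(2), 1994.

\bibitem{Val84}
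Leslie~G. Valiant.
\newblock Short monotone formulae for the majority function.
\newblock {\em Journal of Algorithms}, 5(3), 1984.

\bibitem{vEB97}
Peter van Emde Boas.
\newblock The convenience of tilings.
\newblock In {\em Complexity, Logic, and Recursion Theory}. Marcel Dekker, 1997.

\bibitem{Zac88}
Stathis Zachos.
\newblock Probabilistic quantifiers and games.
\newblock {\em Journal of Computer and System Sciences}, 36(3), 1988.

\end{thebibliography}
\end{document}
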